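\documentclass[10pt]{amsart}

\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\la}{\langle}
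\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\SDP}{\mathsf{SDP}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\begin{document}

\title[Rank of the semidefinite relaxation of the SK model]{Rank of the semidefinite relaxation of the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rank of the optimal solution of the Max-Cut semidefinite program with an $N\times N$ Gaussian cost matrix. It is asymptotic to $\frac52(4N/15\pi)^{2/5}$. This proves the $N^{2/5}$ law predicted by Hastings for the ground state of the spin glass with infinitely many spin components, and identifies its constant. The optimal value per site is $2-(\frac57+o(1))(15\pi/4N)^{2/5}$, and the optimizer is asymptotically an explicit function of the cost matrix. We also show that this rank is the sharp threshold for the Burer--Monteiro factorization: slightly above it, every second-order critical point solves the semidefinite program, whereas the worst-case threshold is about $\sqrt{2N}$.
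\end{abstract}

\maketitle

\section{Introduction}
Throughout, $\la A,B\ra:=\Tr(A^\T B)$ for real matrices of the same size, and $\|A\|$, $\|A\|_\F$, $\|A\|_*$ are the operator, Frobenius, and trace norms. The Euclidean norm of a vector is $|v|$. For symmetric $A$, its positive part is $(A)_+$. For $\lambda\in\R^N$, we set $D_\lambda:=\diag(\lambda_1,\ldots,\lambda_N)$. An event holds \emph{with high probability} if its probability tends to one as $N\to\infty$.

Let $W$ be an $N\times N$ matrix from the Gaussian orthogonal ensemble. Thus $W$ is symmetric, and $(W_{ij})_{i\leq j}$ are independent centered Gaussian variables with $\E W_{ij}^2=(1+\delta_{ij})/N$. Define
\begin{equation}\label{eq:sdp}
\SDP(W):=\max_{X\in\cX_N}\la W,X\ra,
\qquad\text{where}\qquad
\cX_N:=\{X\succeq0:X_{ii}=1\text{ for every }i\}.
\end{equation}
The support function of a compact convex set is differentiable almost everywhere, so the maximizer $X^*$ is almost surely unique.

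The matrices of rank at most $p$ in $\cX_N$ are those of the form $YY^\T$, where $Y\in\R^{N\times p}$ has rows $y_1,\ldots,y_N$ of unit length. For $p=1$, maximizing $\la W,YY^\T\ra$ is the ground-state problem of the Sherrington--Kirkpatrick model. For $p\geq N$, it is \eqref{eq:sdp}. Hence $\rank X^*$ is the number of spin components that the ground state uses when arbitrarily many are available. Convex geometry gives $\rank X^*\leq\sqrt{2N}$. Hastings \cite{hastings} predicted that the true order is $N^{2/5}$. To state the results, set
\begin{equation}\label{eq:scales}
\eta:=\left(\frac{15\pi}{4N}\right)^{2/5}
\qquad\text{and}\qquad
r_N:=\frac5{2\eta}\approx0.932\,N^{2/5}.
\end{equation}

\begin{theorem}\label{thm:rank}
The following limits hold in probability:
\begin{equation}\label{eq:rank}
\lim_{N\to\infty}\frac{\rank X^*}{r_N}=1
\qquad\text{and}\qquad
\lim_{N\to\infty}\left\|\frac{X^*}N-\bigl(W-(2-\eta)I\bigr)_+\right\|_*=0.
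\end{equation}
\end{theorem}

The first limit concerns the exact rank. The second limit does not bound the rank from above, since it cannot detect small nonzero eigenvalues.

\begin{theorem}\label{thm:value}
There is $C<\infty$ such that, with high probability,
\begin{equation*}
\left|\frac1N\SDP(W)-2+\frac57\,\eta\right|\leq CN^{-1/50}\eta.
\end{equation*}
\end{theorem}

\smallskip
\noindent\textbf{Low-rank factorizations.}
The method of Burer and Monteiro \cite{burer-monteiro} attempts to solve \eqref{eq:sdp} by local search over matrices $Y\in\R^{N\times p}$ with unit rows. This problem is not convex. Its necessary conditions for local optimality are the following.

\begin{definition}[Second-order critical point]\label{def:critical}
Let $Y\in\R^{N\times p}$ have unit rows, and set $\lambda_i:=(WYY^\T)_{ii}$ and $H:=D_\lambda-W$. We call $Y$ \emph{critical} if $HY=0$. We call it \emph{second-order critical} if, in addition, $\la Z,HZ\ra\geq0$ for every $Z\in\R^{N\times p}$ whose rows satisfy $z_i\cdot y_i=0$.
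\end{definition}

\begin{theorem}\label{thm:landscape}
For every $\theta\in(0,1)$, there is $c>0$ such that the following hold with high probability, simultaneously for all $p$.
\begin{enumerate}
\item If $p\geq(1+\theta)r_N$, then every second-order critical $Y\in\R^{N\times p}$ satisfies $YY^\T=X^*$.
\item If $p\leq(1-\theta)r_N$, then every $Y\in\R^{N\times p}$ with unit rows satisfies $\la W,YY^\T\ra\leq\SDP(W)-cN^{3/5}$.
\end{enumerate}
\end{theorem}

The proofs use orthogonal invariance and Gaussian comparison. We do not treat other laws for the entries, or the fluctuations of the rank.

\smallskip
\noindent\textbf{Method.}
We start from an idea of Chen, Xiang, and Zhang \cite[Lemmas 2.1 and 2.4 and Theorem 3.11]{chen-xiang-zhang}, who maximize a random quadratic form over a product of a fixed number of spheres. They choose diagonal multipliers so that a state near the spectral edge gives the correct mass to each sphere. They then normalize the blocks, at a cost that is quadratic in the remaining imbalance. The same multipliers certify the matching upper bound. With finitely many constraints, rank one is enough to leading order.

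We apply this scheme to the $N$ constraints in \eqref{eq:sdp}. Let $S\succeq0$ have trace one and be supported on eigenvectors near the upper edge of $W$. The diagonal of $NS$ fluctuates at scale $\|S\|_\F$. We show that the multipliers which balance it are half of these fluctuations, and that balancing costs $\frac12\|S\|_\F^2$ per site. This reduces \eqref{eq:sdp} to the minimization of
\begin{equation}\label{eq:J}
\cJ(S):=\la2I-W,S\ra+\frac12\|S\|_\F^2,
\end{equation}
whose two terms are comparable when $S$ has rank of order $N^{2/5}$. Since $(N^{2/5})^2\ll N$, concentration on the orthogonal group makes the reduction uniform in $S$. For the exact rank, we must also exclude null vectors of the dual matrix created by a few unusually small multipliers. A cavity estimate does this.

\smallskip
\noindent\textbf{Related works.}
Hastings \cite{hastings} obtained the exponent $2/5$ by nonrigorous arguments, and observed that the site-dependent multipliers shift the energy away from that of the spherical model. Aspelmeier and Moore \cite{aspelmeier-moore} interpreted the phenomenon as a Bose--Einstein condensation into order $N^{2/5}$ modes. Lee, Dhar, and Young \cite{lee-dhar-young} studied it numerically. The heuristic competition between the two terms in \eqref{eq:J} belongs to this literature. Javanmard, Montanari, and Ricci-Tersenghi \cite{javanmard} used the same vector spin models to analyze semidefinite relaxations in statistics.

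On the rigorous side, Montanari and Sen \cite{montanari-sen} proved that $\SDP(W)/N\to2$ by rescaling a spectral projection. Barvinok \cite{barvinok} and Pataki \cite{pataki} showed that an extreme point of $\cX_N$ of rank $k$ satisfies $k(k+1)/2\leq N$. Bhardwaj and Narayanan \cite{bhardwaj-narayanan} recently studied the ranks of optimal solutions of this relaxation; for random weights, they use a feasible matrix built from edge eigenvectors and a comparison between Gaussian and sign entries. We know of no earlier proof of the exponent $2/5$, or of an upper bound $o(\sqrt N)$ on $\rank X^*$.

For the factorized problem, Boumal, Voroninski, and Bandeira \cite{boumal} proved that, for almost every cost matrix, all second-order critical points are optimal once $p(p+1)/2>N$. Waldspurger and Waters \cite{waldspurger-waters} showed that this is essentially sharp among statements valid for almost every cost matrix. Theorem~\ref{thm:landscape} gives the threshold for typical ones. Mei, Misiakiewicz, Montanari, and Oliveira \cite{mei} proved that second-order critical points are within $O(N\|W\|/p)$ of the optimal value. Lemma~\ref{lem:second-order} is a weighted version of their argument with random tangent directions.

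\smallskip
\noindent\textbf{Organization.}
Section~\ref{sec:value} establishes the reduction to \eqref{eq:J}, and deduces Theorem~\ref{thm:value} and the shape of near-optimal solutions. Section~\ref{sec:rank} bounds the null space of the dual matrix and proves Theorems~\ref{thm:rank} and~\ref{thm:landscape}. Appendix~\ref{app} proves the random-matrix estimates in Proposition~\ref{prop:estimates}.

\section{Optimal value and near-optimal solutions}\label{sec:value}

\subsection{The spectral edge}

Set
\begin{equation*}
L:=2I-W,\qquad L_\eta:=L+2\eta I,\qquad\eps:=N^{-1/50},\qquad K:=\lfloor N^{3/4}\rfloor,\qquad M:=\lfloor N^{9/20}\rfloor.
\end{equation*}
For $X\in\cX_N$, we have $\la W,X\ra=2N-\la L,X\ra$, and we write $\Gamma(X):=\SDP(W)-\la W,X\ra$. Let $e_1\leq\cdots\leq e_N$ be the eigenvalues of $L$. Its eigenvectors $u_1,\ldots,u_N$ can be taken as the columns of a Haar matrix $O\in SO(N)$ independent of the eigenvalues.

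Define $\bar e_a$ by $\frac1{2\pi}\int_0^{\bar e_a}\sqrt{u(4-u)}\,\d u=a/N$. Eigenvalue rigidity \cite[Theorem 2.2]{erdos-yau-yin} implies that, with high probability,
\begin{equation}\label{eq:rigidity}
\max_{a\leq N}|e_a-\bar e_a|\leq N^{-3/5}.
\end{equation}
Except in Lemmas~\ref{lem:comparison} and~\ref{lem:cavity}, we condition on eigenvalues satisfying \eqref{eq:rigidity}, and all estimates are uniform over them. In particular, for large $N$,
\begin{equation}\label{eq:L-bounds}
\|W\|\leq2+N^{-3/5},\qquad L_\eta\succeq\eta I,\qquad\text{and}\qquad L^2\preceq5L_\eta.
\end{equation}
By \eqref{eq:scales}, we have $\bar e_a=\eta\,(2a\eta/5)^{2/3}\bigl(1+O((a/N)^{2/3})\bigr)$. Hence
\begin{equation}\label{eq:edge-measure}
\eta\sum_{a=1}^N\delta_{e_a/\eta}\longrightarrow\nu(\d u):=\frac{15}4\sqrt u\,\1_{\{u>0\}}\,\d u\qquad\text{vaguely}.
\end{equation}
Let $\zeta$ solve $\sum_a(\zeta-e_a)_+=1$, and set $P:=(\zeta I-L)_+$ and $r:=\rank P$. The integrals of $1$, $1-u$, and $(1-u)^2$ against $\nu$ over $[0,1]$ are $\frac52$, $1$, and $\frac47$. Comparing sums with integrals gives
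\begin{equation}\label{eq:P-values}
\zeta=\eta(1+O(\eps)),\qquad r=r_N(1+O(\eps)),\qquad
\cJ(P)=\zeta-\frac12\|P\|_\F^2=\frac57\eta\,(1+O(\eps)).
\end{equation}

Let $U$ consist of the first $K$ columns of $O$, let $\cT$ be their span, and let $\Pi_V$ denote the orthogonal projection onto a subspace $V$. We identify a $K\times K$ matrix $S$ with the operator $USU^\T$ when needed. Define
\begin{equation*}
\Lambda:=\diag\bigl(\max\{e_a,\eta\}\bigr)_{a\leq K}
\qquad\text{and}\qquad
R:=\sum_{a>K}e_a^{-1}u_au_a^\T.
\end{equation*}
On $\cT$, we have $\pm L\preceq\Lambda\preceq L_\eta$. Since $\frac1{2\pi}\int_0^4u^{-1}\sqrt{u(4-u)}\,\d u=1$, \eqref{eq:rigidity} gives
\begin{equation}\label{eq:sums}
\Tr\Lambda^{-1}\leq CN^{11/12},\qquad\|R\|\leq CN^{1/6},\qquad
\bar m:=\frac{\Tr R}{N-K}=1+O(N^{-1/12}).
\end{equation}

The constants $c,C$ may depend on fixed parameters such as $C_0$ and $\theta$, but not on $N$. Matrices with $N$ rows are padded with zero columns whenever this is needed to compare them. For $B\subset\{1,\ldots,N\}$, the coordinate projection onto $\R^B$ is $I_B$.

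\subsection{A Gaussian comparison}

For a subspace $V\subset\R^N$ of dimension $k\geq1$, define
\begin{equation}\label{eq:profile}
X_V:=\frac Nk\Pi_V\qquad\text{and}\qquad\rho(V):=\bigl(\sqrt{(X_V)_{ii}}\bigr)_{i\leq N}.
\end{equation}

\begin{lemma}\label{lem:comparison}
With high probability, for every $X\in\cX_N$ and every subspace $V$ of any dimension $k\geq1$,
\begin{align}
\|X\|_\F^2&\leq CN\bigl(\la L,X\ra+\sqrt N\log N\bigr),\label{eq:frobenius}\\
|\rho(V)-\1|^2&\leq2\la L,X_V\ra+4N/k+2\sqrt N\log N.\label{eq:flat}
\end{align}
\end{lemma}

\begin{proof}
\step{Step 1: Comparison of increments.}
Write a positive semidefinite matrix of trace $N$ as $X=NQD_sQ^\T$, where $Q$ is orthogonal and $s$ is a probability vector. For two such pairs, put $A:=Q^\T Q'$. Then
\begin{align*}
2\|QD_s-Q'D_{s'}\|_\F^2-N^{-2}\|X-X'\|_\F^2
&=|s|^2+|s'|^2-4\sum_as_as_a'A_{aa}+2\sum_{a,b}s_as_b'A_{ab}^2\\
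&\geq|s-s'|^2+2\sum_as_as_a'(1-A_{aa})^2\geq0,
\end{align*}
which is a case of the Araki--Yamagami inequality \cite{araki-yamagami}. Let $\gamma$ be an $N\times N$ matrix of independent standard Gaussian variables. Since $\E\la W,X-X'\ra^2=2\|X-X'\|_\F^2/N$, the increments of $\la W,X\ra$ are dominated in $L^2$ by those of $2\sqrt N\la\gamma,QD_s\ra$. By Cauchy--Schwarz in each row, the latter process is at most $2\sum_i\sqrt{X_{ii}f_i(s)}$, where $f_i(s):=\sum_as_a\gamma_{ia}^2$. The Sudakov--Fernique inequality for processes with equal means \cite{chatterjee} gives, for any set of pairs $(Q,s)$ and any continuous deterministic $h$,
\begin{equation}\label{eq:SF}
\E\sup\{\la W,X\ra+h(X)\}\leq\E\sup\Bigl\{2\sum_i\sqrt{X_{ii}f_i(s)}+h(X)\Bigr\}.
\end{equation}
Each $\la W,X\ra$ has variance at most $2N$. Thus the supremum on the left exceeds its mean by $\frac12\sqrt N\log N$ with probability at most $e^{-c\log^2N}$.

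\step{Step 2: Proof of \eqref{eq:frobenius}.}
The function $\psi(y):=1+y-\frac16\min\{(y-1)^2,1\}$ is $2$-Lipschitz and dominates $2\sqrt y$ on $[0,\infty)$. The variable $f_i(s)-1$ is centered, with variance $2|s|^2$ and fourth moment at most $C|s|^4$. The Paley--Zygmund inequality therefore gives $\E\psi(f_i(s))\leq2-c_0|s|^2$ for some $c_0>0$. By symmetrization and contraction,
\begin{equation*}
\E\sup_s\Bigl|\sum_i\bigl(\psi(f_i(s))-\E\psi(f_i(s))\bigr)\Bigr|
\leq C\,\E\max_a\Bigl|\sum_i\epsilon_i\gamma_{ia}^2\Bigr|\leq C\sqrt{N\log N},
\end{equation*}
where the $\epsilon_i$ are independent signs. With $X\in\cX_N$ and $h(X)=c_0\|X\|_\F^2/N=c_0N|s|^2$, the right-hand side of \eqref{eq:SF} is thus at most $2N+C\sqrt{N\log N}$.

\step{Step 3: Proof of \eqref{eq:flat}.}
Take $s=(1/k,\ldots,1/k,0,\ldots,0)$, so that $X=X_V$, and $h=\frac12|\rho-\1|^2$. Put $\phi_i:=\sqrt{f_i(s)}$. Since $|\rho|^2=N$ and $\frac12|\rho-\1|^2\leq|\rho-\phi|^2+|\phi-\1|^2$, we have
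\begin{equation*}
2\rho\cdot\phi+\tfrac12|\rho-\1|^2\leq N+|\phi|^2+|\phi-\1|^2.
\end{equation*}
The right-hand side has mean at most $2N+2N/k$. A union bound over $k$ completes the proof.
\end{proof}

\subsection{The balancing multipliers}

Enlarge the probability space so that $G=\sqrt N\,UT$ is the Gram--Schmidt factorization of an $N\times K$ standard Gaussian matrix $G$, with $T$ upper triangular and independent of $O$. Let $g_1,\ldots,g_N\in\R^K$ be the rows of $G$. For $x\in\cT$, put $\hat x:=T^{-1}U^\T x$, so that $x=N^{-1/2}G\hat x$. For a symmetric $K\times K$ matrix $S$, define
\begin{equation}\label{eq:multipliers}
d_i:=\frac12\bigl(g_i^\T Sg_i-\Tr S\bigr)\qquad\text{and}\qquad D:=\diag(d_1,\ldots,d_N).
\end{equation}

\begin{proposition}\label{prop:estimates}
Fix $C_0<\infty$, and let $S$ be deterministic with $\|S\|_\F^2\leq C_0\eta$. The following estimates hold with a probability that tends to one uniformly in $S$:
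\begin{gather}
\|T^{\pm1}-I\|+\|\Lambda^{1/2}(T^{\pm1}-I)\Lambda^{-1/2}\|\leq CN^{-1/8},\label{eq:T}\\
\|D\|\leq\sqrt\eta\log^2N,\qquad|\Tr D|\leq\eps N\eta,\label{eq:D}\\
\bigl\|\Lambda^{-1/2}\bigl(N^{-1}G^\T DG-S\bigr)\Lambda^{-1/2}\bigr\|\leq\eps,\label{eq:first}\\
\bigl\|N^{-1}G^\T D^2G-\tfrac12\|S\|_\F^2I-2S^2\bigr\|\leq\eps\eta,\label{eq:second}\\
w^\T Rw\leq(1+\eps)|w|^2\qquad\text{for every $B$ with $|B|\leq K$ and every }w\in D\cT+\R^B.\label{eq:bulk}
\end{gather}
Moreover, with high probability, for every $B$ and every subspace $V$ with $\dim V\geq\log^2N$,
\begin{equation}\label{eq:sparse}
\la\Pi_\cT I_B\Pi_\cT,X_V\ra\leq C|B|+\eps\la L_\eta,X_V\ra.
\end{equation}
\end{proposition}

The proof is in Appendix~\ref{app}. The next lemma shows that adding $D$ to $L$ has the effect of adding $S-\frac12\|S\|_\F^2I$ at the edge.

\begin{lemma}\label{lem:certificate}
Suppose that \eqref{eq:T}--\eqref{eq:bulk} hold. For $|B|\leq K$ and $v=x+z$ with $x\in\cT$ and $z\in\cT^\perp$, we have
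\begin{equation}\label{eq:certificate}
v^\T(L+D)v\geq x^\T Lx+\hat x^\T S\hat x-\tfrac12\|S\|_\F^2|x|^2-2|S\hat x|^2+|I_B(z+Dx)|^2-C\eps\,v^\T L_\eta v.
\end{equation}
\end{lemma}

\begin{proof}
Equations \eqref{eq:T}, \eqref{eq:first}, and \eqref{eq:second} give
\begin{equation*}
x^\T Dx\geq\hat x^\T S\hat x-C\eps\,x^\T L_\eta x
\qquad\text{and}\qquad
|Dx|^2\leq\tfrac12\|S\|_\F^2|x|^2+2|S\hat x|^2+C\eps\eta|x|^2.
\end{equation*}
By \eqref{eq:sums} and \eqref{eq:D}, we have $\|D\|\|R\|\leq\eps$, so $|z^\T Dz|\leq\eps z^\T Lz$. Let $w$ be the projection of $z$ onto $D\cT+\R^B$. Since $|w|^4=(z\cdot w)^2\leq(z^\T Lz)(w^\T Rw)$, \eqref{eq:bulk} gives $|w|^2\leq(1+\eps)z^\T Lz$. Hence
\begin{equation*}
(1+\eps)z^\T Lz+2z^\T Dx\geq|w+Dx|^2-|Dx|^2\geq|I_B(z+Dx)|^2-|Dx|^2.
\end{equation*}
Adding these estimates proves \eqref{eq:certificate}.
\end{proof}

Let $d^0$ and $D^0$ be given by \eqref{eq:multipliers} with $S=P$, and define
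\begin{equation*}
\lambda^0:=(2-\cJ(P))\1+d^0\qquad\text{and}\qquad H^0:=D_{\lambda^0}-W=L+D^0-\cJ(P)I.
\end{equation*}

\begin{corollary}\label{cor:certificate}
With high probability, for all $B$ and $v=x+z$ as in Lemma~\ref{lem:certificate},
\begin{equation}\label{eq:H0}
v^\T H^0v\geq x^\T(L-\zeta I)_+x+|I_B(z+D^0x)|^2-C\eps\,v^\T L_\eta v.
\end{equation}
Moreover,
\begin{equation}\label{eq:coercive}
L_\eta\preceq3H^0+C\eta I\qquad\text{and}\qquad H^0\succeq-C\eps\eta I.
\end{equation}
\end{corollary}

\begin{proof}
Apply \eqref{eq:certificate} with $S=P$. Since $\|P\|\leq2\eta$, replacing $\hat x^\T P\hat x-2|P\hat x|^2$ by $x^\T Px$ costs at most $C\eps\eta|x|^2$. Now use $L+P=\zeta I+(L-\zeta I)_+$, the identity in \eqref{eq:P-values}, and $\cJ(P)|z|^2\leq\eps z^\T Lz$. This gives \eqref{eq:H0}.

With $S=2P$, \eqref{eq:certificate} gives $L+2D^0\succeq-C\eta I-C\eps L_\eta$. Since $H^0=\frac12L+\frac12(L+2D^0)-\cJ(P)I$, the first inequality in \eqref{eq:coercive} follows. Substituting it into $H^0\succeq-C\eps L_\eta$ gives the second.
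\end{proof}

\subsection{Normalization of the rows}

The same multipliers turn a state at the edge into a feasible point.

\begin{lemma}\label{lem:primal}
Fix $C_0<\infty$. Let $S\succeq0$ be a deterministic $K\times K$ matrix with $\Tr S=1$ and $\|S\|+\la L_\eta,S\ra\leq C_0\eta$. With high probability, uniformly in $S$, there is $Y\in\R^{N\times K}$ with unit rows such that
\begin{equation}\label{eq:primal}
\|Y\|^2\leq CN\eta,\qquad\|Y-\sqrt N\,US^{1/2}\|_\F\leq C\eps\sqrt N,\qquad\la L,YY^\T\ra\leq N\cJ(S)+C\eps N\eta.
\end{equation}
\end{lemma}

\begin{proof}
\step{Step 1: The corrected state.}
Proposition~\ref{prop:estimates} applies because $\|S\|_\F^2\leq\|S\|$. Set $Y_0:=GS^{1/2}=\sqrt N\,UTS^{1/2}$ and $Y_1:=Y_0-RDY_0$. By \eqref{eq:second},
\begin{equation}\label{eq:DY}
\|DY_0\|_\F^2\leq\tfrac N2\|S\|_\F^2+C\eps N\eta\qquad\text{and}\qquad\|DY_0\|^2\leq CN\eta^2.
\end{equation}
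The columns of $Y_0$ lie in $\cT$, and those of $RDY_0$ lie in $\cT^\perp$. Therefore
\begin{equation}\label{eq:Y1-energy}
\la Y_1,LY_1\ra=\la Y_0,LY_0\ra+\la DY_0,RDY_0\ra
\stackrel{\eqref{eq:T},\eqref{eq:bulk},\eqref{eq:DY}}{\leq}N\cJ(S)+C\eps N\eta.
\end{equation}
Since $\|R\|\sqrt\eta\leq\eps$, \eqref{eq:T} and \eqref{eq:DY} also show that $Y_1$ satisfies the first two bounds in \eqref{eq:primal}.

\step{Step 2: The remaining imbalance.}
Put $\Xi:=R-\bar m\Pi_{\cT^\perp}$. Then
\begin{equation*}
Y_1=(I-D)Y_0-\Xi DY_0+E,\qquad\text{where}\qquad E:=(1-\bar m)\Pi_{\cT^\perp}DY_0+\Pi_\cT DY_0.
\end{equation*}
We have $U^\T DY_0=\sqrt N(T^{-1})^\T(N^{-1}G^\T DG)S^{1/2}$. Thus \eqref{eq:sums}, \eqref{eq:first}, and \eqref{eq:DY} give $\|E\|_\F\leq C\eps\sqrt{N\eta}$.

Let $y_i$ and $\xi_i$ be the rows of $Y_0$ and $\Xi DY_0$. Since $|y_i|^2=1+2d_i$, the term linear in $d_i$ cancels in $|(1-d_i)y_i|^2=1-3d_i^2+2d_i^3$. Consequently,
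\begin{equation}\label{eq:row-error}
\bigl||(1-d_i)y_i-\xi_i|-1\bigr|\leq4d_i^2+4|y_i\cdot\xi_i|+|\xi_i|^2.
\end{equation}
Given $G$, the matrix $\Xi$ is a uniformly rotated traceless matrix on $\cT^\perp$, with $\|\Xi\|_\F^2\leq\|R\|\Tr R\leq CN^{7/6}$. If $A$ is symmetric and traceless and $\omega$ is uniform on the unit sphere of $\R^n$, then $\|\omega^\T A\omega\|_{L^4}\leq C\|A\|_\F/n$; this follows by multiplying $\omega$ by an independent Gaussian radius. Polarization gives $\|w^\T\Xi w'\|_{L^4}\leq CN^{-5/12}|w||w'|$, conditionally on $G$, for $G$-measurable $w,w'$. By \eqref{eq:DY},
\begin{equation*}
\E[|\xi_i|^4\mid G]\leq CN^{1/3}\eta^2\qquad\text{and}\qquad\E[(y_i\cdot\xi_i)^2\mid G]\leq CN^{1/6}\eta^2.
\end{equation*}
Since $N^{1/3}\eta=o(\eps^2)$, Markov's inequality and \eqref{eq:D} show that the squares of \eqref{eq:row-error} sum to at most $\eps^2N\eta$ with high probability.

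\step{Step 3: Normalization.}
Obtain $Y$ by replacing each row of $Y_1$ with a nearest unit vector. Step~2 gives $\|Y-Y_1\|_\F\leq C\eps\sqrt{N\eta}$. Equations \eqref{eq:L-bounds} and \eqref{eq:Y1-energy} give $\|LY_1\|_\F\leq C\sqrt{N\eta}$. Hence $\la Y,LY\ra\leq\la Y_1,LY_1\ra+C\eps N\eta$, and \eqref{eq:primal} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:value}]
For $X\in\cX_N$, \eqref{eq:D} and \eqref{eq:coercive} give
\begin{equation*}
\la L,X\ra=\la H^0,X\ra-\Tr D^0+N\cJ(P)\geq N\cJ(P)-C\eps N\eta.
\end{equation*}
Lemma~\ref{lem:primal} with $S=P$ gives a feasible point attaining this bound up to $C\eps N\eta$. Thus
\begin{equation}\label{eq:value}
\la L,X^*\ra=N\cJ(P)+O(\eps N\eta),
\end{equation}
and \eqref{eq:P-values} completes the proof.
\end{proof}

\subsection{A uniform variational principle}

So far, $S$ has been fixed before the eigenvectors are sampled. We now remove this restriction. Let $\cT_M$ be the span of $u_1,\ldots,u_M$, and set $S_X:=N^{-1}\Pi_{\cT_M}X\Pi_{\cT_M}$. Call a matrix $F$ with $N$ rows \emph{$C_0$-admissible} if its columns lie in $\cT_M$ and $S^F:=FF^\T/N$ satisfies
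\begin{equation*}
\Tr S^F=1\qquad\text{and}\qquad\|S^F\|_\F^2+\la L_\eta,S^F\ra\leq C_0\eta.
\end{equation*}

\begin{proposition}\label{prop:uniform}
Fix $C_0<\infty$. With high probability, the following hold.
\begin{enumerate}
\item Every $X\in\cX_N$ with $\la L,X\ra\leq C_0N\eta$ satisfies $\Tr S_X\geq1-\eps$ and
\begin{equation}\label{eq:uniform-lower}
\la L,X\ra\geq N\cJ(S_X)-C\eps N\eta.
\end{equation}
\item For every $C_0$-admissible $F$, there is $Y$ with unit rows such that, uniformly in $F$,
\begin{equation}\label{eq:uniform-upper}
\|Y-F\|_\F=o(\sqrt N)\qquad\text{and}\qquad\la L,YY^\T\ra\leq N\cJ(S^F)+o(N\eta).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We use concentration on $SO(N)$ \cite[Theorem 5.17]{meckes}: a function that is $\ell$-Lipschitz for $\|\cdot\|_\F$ deviates from its median by at least $t$ with probability at most $Ce^{-cNt^2/\ell^2}$. All nets below have at most $\exp(CM^2\log N)$ points, and
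\begin{equation}\label{eq:entropy-budget}
M^2\log N=o\bigl(N\eps^2/\log^4N\bigr).
\end{equation}

\step{Step 1: Proof of (1).}
The trace bound follows from $1-\Tr S_X\leq C\eta/e_{M+1}\leq CN^{-1/30}$. By \eqref{eq:frobenius}, the matrices under consideration satisfy $\|X\|_\F\leq C_1N\sqrt\eta$ for some $C_1$.

Fix a symmetric $M\times M$ matrix $S$ with $\|S\|_\F\leq C_1\sqrt\eta$, and a constant $C_2$ to be chosen. Let $\mathcal K_S$ be the set of $\Sigma\succeq0$ of trace one for which $X:=NO\Sigma O^\T$ satisfies
\begin{equation*}
\|X\|_\F\leq C_1N\sqrt\eta,\qquad\la L,X\ra\leq C_0N\eta,\qquad
\frac{\la L,X\ra}N\leq\la L+S,S_X\ra-\frac12\|S\|_\F^2-C_2\eps\eta.
\end{equation*}
These conditions involve only $\Sigma$, $S$, and the eigenvalues, so $\mathcal K_S$ does not depend on $O$. If it is nonempty, define
\begin{equation*}
\Psi_S(O):=\min_{\Sigma\in\mathcal K_S}\sum_{i=1}^N\bigl|N(O\Sigma O^\T)_{ii}-1\bigr|.
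\end{equation*}
Since $\|O\Sigma O^\T-O'\Sigma O'^\T\|_*\leq2\|\Sigma\|_\F\|O-O'\|_\F$, this function is $2C_1N\sqrt\eta$-Lipschitz.

Sum \eqref{eq:certificate}, with $B=\varnothing$, over the columns of $X^{1/2}$. Replacing $\hat x^\T S\hat x$ by $x^\T Sx$ costs at most $CN^{-1/8}\|S\|_\F\|X\|_\F$ in total, and the terms $|S\hat x|^2$ sum to at most $C\|S\|_\F^2\|X\|$. Both are $O(\eps N\eta)$. Since $e_a\geq0$ for $a>M$, we obtain
\begin{equation*}
\la L+D,X\ra\geq N\la L+S,S_X\ra-\tfrac N2\|S\|_\F^2-C\eps N\eta.
\end{equation*}
For $C_2$ large, this and \eqref{eq:D} give $\sum_id_i(X_{ii}-1)\geq\eps N\eta$ for every $\Sigma\in\mathcal K_S$. Therefore the median of $\Psi_S$ is at least $\eps N\sqrt\eta/\log^2N$, and
\begin{equation*}
\P(\Psi_S(O)=0)\leq C\exp\bigl(-cN\eps^2/\log^4N\bigr).
\end{equation*}
By \eqref{eq:entropy-budget}, with high probability, no $X\in\cX_N$ comes from $\mathcal K_S$ for any $S$ in an $N^{-1}$-net. Choose $S$ in the net with $\|S-S_X\|_\F\leq N^{-1}$. The identity $\la L+S,S_X\ra-\frac12\|S\|_\F^2=\cJ(S_X)-\frac12\|S-S_X\|_\F^2$ proves \eqref{eq:uniform-lower}.

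\step{Step 2: Proof of (2) when $\|S^F\|\leq C_3\eta$.}
For a deterministic $M\times M$ matrix $S$ as in Lemma~\ref{lem:primal}, let $\Phi_S(O)$ be the minimum of
\begin{equation*}
\Bigl(\|L_\eta^{1/2}Y\|_\F-\sqrt{N(\cJ(S)+2\eta)}\Bigr)_++\sqrt\eta\,\|Y-\sqrt N\,US^{1/2}\|_\F
\end{equation*}
over $Y$ with unit rows and $\|Y\|^2\leq CN\eta$. This expression depends on $O$ only through $O^\T Y$, so $\Phi_S$ is $C\sqrt{N\eta}$-Lipschitz. Lemma~\ref{lem:primal} bounds its median by $C\eps\sqrt{N\eta}$. By \eqref{eq:entropy-budget}, such a bound holds simultaneously on an $N^{-2}$-net of these matrices $S$. The Powers--St\o rmer inequality
\begin{equation}\label{eq:powers}
\|A^{1/2}-A'^{1/2}\|_\F^2\leq\|A-A'\|_*\qquad(A,A'\succeq0)
\end{equation}
extends the last two bounds in \eqref{eq:primal} from the net to every $S$. Finally, $F=\sqrt N\,U(S^F)^{1/2}Q$ for some $Q$ with orthonormal rows, and we replace $Y$ by $YQ$.

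\step{Step 3: Truncation.}
For general admissible $F$, let $S':=\min\{S^F,C_3\eta\}$ in the sense of functional calculus. Then $\Tr(S^F-S')\leq C_0/C_3$ and $\cJ(S')\leq\cJ(S^F)+N^{-3/5}$. Apply Step~2 to $S'/\Tr S'$ and use \eqref{eq:powers}. The additional relative errors in \eqref{eq:uniform-upper} tend to zero as $C_3\to\infty$. Letting $C_3$ grow sufficiently slowly with $N$ proves (2).
\end{proof}

We use only countably many events of high probability, indexed by rational values of the fixed parameters. By a diagonal argument, there are events $\Omega_N$ with $\P(\Omega_N)\to1$ on which each of them holds for all large $N$; we include the event in Lemma~\ref{lem:cavity} below. From now on, $o(\cdot)$ refers to an arbitrary sequence of realizations in $\Omega_N$, possibly along a subsequence.

\begin{corollary}\label{cor:shape}
If $X\in\cX_N$ and $\Gamma(X)=o(N\eta)$, then $\|X/N-P\|_*=o(1)$ and $\rank X\geq(1-o(1))r$.
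\end{corollary}

\begin{proof}
We have
\begin{equation*}
\cJ(S_X)-\cJ(P)=\zeta(\Tr S_X-1)+\la(L-\zeta I)_+,S_X\ra+\tfrac12\|S_X-P\|_\F^2.
\end{equation*}
By \eqref{eq:value} and Proposition~\ref{prop:uniform}(1), the last two terms are $o(\eta)$. Let $\Pi$ be the spectral projection of $L$ on $(-\infty,2\zeta]$. Then $\la\Pi,X/N\ra=1-o(1)$, so $\|X-\Pi X\Pi\|_*=o(N)$ by Cauchy--Schwarz. Since $\rank\Pi\leq C/\eta$, we also have $\|\Pi S_X\Pi-P\|_*\leq C\eta^{-1/2}\|S_X-P\|_\F=o(1)$. This proves the first assertion. If $\rank X\leq(1-\theta)r$, then $\|X/N-P\|_*\geq\sum_{a>(1-\theta)r}(\zeta-e_a)_+$, which is bounded away from zero by \eqref{eq:edge-measure}.
\end{proof}

\section{Exact rank and critical points}\label{sec:rank}

Set $\lambda^*_i:=(WX^*)_{ii}$ and $H^*:=D_{\lambda^*}-W$. Semidefinite duality gives $H^*\succeq0$ and $H^*X^*=0$. For a critical $Y$, with $\lambda$ as in Definition~\ref{def:critical}, we have $(D_\lambda-2I)Y=-LY$. Since the rows of $Y$ have unit length,
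\begin{equation}\label{eq:lambda-l2}
|\lambda-2\cdot\1|^2=\|LY\|_\F^2\leq5\la L_\eta,YY^\T\ra.
\end{equation}

\subsection{A lower bound on the multipliers}

Lowering one diagonal entry of $2I-W$ by more than $1$ creates an eigenvalue outside the bulk. The next lemma keeps every optimal multiplier away from this transition.

\begin{lemma}\label{lem:cavity}
With high probability, $\min_i\lambda_i^*\geq6/5$.
\end{lemma}

\begin{proof}
\step{Step 1: Removing a site.}
Fix $i$. Let $W'$ be the minor without row and column $i$, and let $w\in\R^{N-1}$ be the off-diagonal part of row $i$. Let $X'=Y'Y'^\T$, $\lambda'$, and $H'$ be the optimizer, multipliers, and dual matrix for $W'$. Deleting row and column $i$ from $X^*$ gives
\begin{equation}\label{eq:remove}
\SDP(W)\leq\SDP(W')+2\lambda_i^*-W_{ii}.
\end{equation}
If $\|W\|\leq3$, then $|\lambda^*|,|\lambda'|\leq3\sqrt N$. Hence $\Gamma(X'\oplus1)\leq C\sqrt N$. By Theorem~\ref{thm:value} and \eqref{eq:frobenius}, with high probability, for every $i$,
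\begin{equation}\label{eq:good-minor}
\|W'\|\leq3,\qquad\|X'\|_\F\leq CN\sqrt\eta,\qquad\Tr H'\leq(2+\eps)N.
\end{equation}
These conditions depend only on $W'$ and imply $\|H'\|_\F\leq6\sqrt N$. Given $W'$ satisfying \eqref{eq:good-minor}, Gaussian tail bounds and the Hanson--Wright inequality \cite[Theorem 6.2.1]{vershynin} show that, outside an event of probability $O(N^{-2})$,
\begin{equation*}
|w|^2=1+o(1),\qquad\max_jw_j^2\leq\frac{C\log N}N,\qquad|Y'^\T w|^2=1+o(1),\qquad w^\T H'w\leq2+o(1).
\end{equation*}
We may therefore assume these estimates for every $i$, together with $\max_i|W_{ii}|=o(1)$.

\step{Step 2: Reinserting the site.}
Put $u:=Y'^\T w/|Y'^\T w|$ and $b:=Y'u$. Then $|b_j|\leq1$ and $|b|^2\leq CN\sqrt\eta$. Normalize the rows of $Y'+\frac12wu^\T$, and write the result as $\widetilde Y=Y'+\frac12wu^\T+E$. The rows of $E$ satisfy $|E_j|\leq|w_jb_j|+w_j^2$. By Cauchy--Schwarz,
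\begin{equation*}
\sum_j(|\lambda_j'|+3)|E_j|^2\leq\frac{C\log N}N\sqrt N\,|b|+\frac{C\log^2N}N=o(1).
\end{equation*}
Since $H'Y'=0$ and $0\preceq H'\preceq D_{\lambda'}+3I$, it follows that
\begin{equation*}
\SDP(W')-\la W',\widetilde Y\widetilde Y^\T\ra=\la\widetilde Y,H'\widetilde Y\ra\leq\tfrac12+o(1)
\qquad\text{and}\qquad
2w^\T\widetilde Yu=3+o(1).
\end{equation*}
Inserting $u$ as row $i$ gives $\SDP(W)\geq\SDP(W')+\frac52-o(1)$. By \eqref{eq:remove}, we conclude that $\lambda_i^*\geq\frac54-o(1)$.
\end{proof}

\subsection{The null space of the dual matrix}

\begin{proposition}\label{prop:kernel}
Fix $\theta>0$ and put $k:=\lceil\theta r\rceil$. Let $Y$ be critical, with $\Gamma(YY^\T)=o(N\eta)$ and $\min_i\lambda_i\geq-3$. Let $V\subset\ker H$ have dimension $k$, let $\rho:=\rho(V)$ be as in \eqref{eq:profile}, and set
\begin{equation*}
B_0:=\{i:\lambda_i<11/10\}\qquad\text{and}\qquad m_0:=\sum_{i\in B_0}\rho_i^2.
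\end{equation*}
Then, for all large $N$,
\begin{equation}\label{eq:kernel-flat}
|\rho-\1|^2\leq C(N\eta+m_0).
\end{equation}
If $V$ is orthogonal to $u_1,\ldots,u_{r+k}$, then also $m_0\geq cN\eta$.
\end{proposition}

\begin{proof}
\step{Step 1: Stability of the multipliers.}
Put $\Delta:=\lambda-\lambda^0$, so that $H^0Y=-D_\Delta Y$. By \eqref{eq:D} and \eqref{eq:value}, we have $\la H^0,YY^\T\ra=o(N\eta)$. Moreover, \eqref{eq:coercive} and $\|H^0\|\leq5$ give $(H^0)^2\preceq5H^0+C\eps\eta I$. Therefore
\begin{equation}\label{eq:Delta}
\sum_i\Delta_i=-\la H^0,YY^\T\ra=o(N\eta)\qquad\text{and}\qquad|\Delta|^2=\|H^0Y\|_\F^2=o(N\eta).
\end{equation}
Choose $\kappa\downarrow0$ so slowly that $B:=\{i:\Delta_i<-\kappa\}$ satisfies $|B|=o(N\eta)$. In particular, $|B|\leq K$. Since $\lambda_i^0=2+o(1)$ uniformly in $i$, we have $B_0\subset B$.

\step{Step 2: Two estimates of $\la H^0,X_V\ra$.}
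Put $\mathcal E:=\la L_\eta,X_V\ra\geq N\eta$ and $m:=\sum_{i\in B}\rho_i^2$. By \eqref{eq:flat},
\begin{equation}\label{eq:m-energy}
|\rho-\1|^2\leq C\mathcal E\qquad\text{and}\qquad m\leq2|B|+2|\rho-\1|^2\leq C\mathcal E.
\end{equation}
Since $V\subset\ker H$, we have $\la H^0,X_V\ra=-\sum_i\Delta_i\rho_i^2$. Expanding $\rho_i^2$ around $1$ gives
\begin{equation*}
-\sum_{i\notin B}\Delta_i\rho_i^2\leq-\sum_i\Delta_i+2|\Delta||\rho-\1|+\kappa|\rho-\1|^2\stackrel{\eqref{eq:Delta},\eqref{eq:m-energy}}{=}o(\mathcal E).
\end{equation*}
We have $-\Delta_i\leq\frac9{10}+o(1)$ on $B\setminus B_0$, and $-\Delta_i\leq6$ on $B_0$. Hence
\begin{equation}\label{eq:kernel-upper}
\la H^0,X_V\ra\leq\tfrac9{10}m+6m_0+o(\mathcal E).
\end{equation}

For a lower bound, sum \eqref{eq:H0} over the columns of $X_V^{1/2}$. In that inequality, $z+D^0x=v-(I-D^0)x$. By \eqref{eq:sparse}, the terms $|I_B(I-D^0)x|^2$ sum to $o(\mathcal E)$. The terms $|I_Bv|^2$ sum to $m\leq C\mathcal E$. Thus $\la H^0,X_V\ra\geq\la\Pi_\cT(L-\zeta I)_+,X_V\ra+m-o(\mathcal E)$. Together with \eqref{eq:kernel-upper}, this gives
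\begin{equation}\label{eq:kernel-main}
\la\Pi_\cT(L-\zeta I)_+,X_V\ra+\tfrac1{10}m\leq6m_0+o(\mathcal E).
\end{equation}

\step{Step 3: Conclusion.}
Equations \eqref{eq:coercive}, \eqref{eq:kernel-upper}, and \eqref{eq:kernel-main} imply $\mathcal E\leq C(N\eta+m_0)+o(\mathcal E)$. With \eqref{eq:m-energy}, this proves \eqref{eq:kernel-flat}.

For the last assertion, we may assume $m_0\leq N\eta$. Then $\mathcal E\leq CN\eta$, so $\la\Pi_{\cT^\perp},X_V\ra\leq\|R\|\mathcal E=o(N)$. If $V$ is orthogonal to $u_1,\ldots,u_{r+k}$, the first term in \eqref{eq:kernel-main} is at least $(1-o(1))N(e_{r+k+1}-\zeta)\geq cN\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Corollary~\ref{cor:shape} gives the lower bound on the rank. It also gives the second limit in \eqref{eq:rank}, because $\|P-(\eta I-L)_+\|_*=O(\eps)$ by \eqref{eq:P-values}.

Fix $\theta>0$ and $k=\lceil\theta r\rceil$. If $\dim\ker H^*\geq r+2k$, then $\ker H^*$ contains a subspace of dimension $k$ orthogonal to $u_1,\ldots,u_{r+k}$. Apply Proposition~\ref{prop:kernel} with $Y=(X^*)^{1/2}$. Lemma~\ref{lem:cavity} gives $B_0=\varnothing$, which contradicts $m_0\geq cN\eta$. Hence $\rank X^*\leq\dim\ker H^*<r+2k$.
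\end{proof}

\subsection{Approximate optimality of second-order critical points}

In the rest of this section, $Y\in\R^{N\times p}$ is second-order critical, $X:=YY^\T$, and $\Gamma:=\Gamma(X)$.

\begin{lemma}\label{lem:second-order}
Let $Q\succeq0$ be a $p\times p$ matrix of trace one, and put $A:=YQY^\T$. For every matrix $Z$ with rows $z_1,\ldots,z_N$, we have
\begin{equation}\label{eq:second-order}
-\la Z,HZ\ra\leq-2\sum_iA_{ii}(HZZ^\T)_{ii}+\sum_i(\lambda_i+\|W\|)A_{ii}|z_i|^2.
\end{equation}
In particular, for $p\geq2$,
\begin{equation}\label{eq:rough}
H\succeq-\frac{2\|W\|}{p-1}I\qquad\text{and}\qquad\Gamma\leq\frac{2N\|W\|}{p-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be centered Gaussian with covariance $Q$. For a column $v$ of $Z$, apply Definition~\ref{def:critical} to the matrix with rows $v_i(g-(g\cdot y_i)y_i)$. The expected inner product of rows $i$ and $j$ is $v_iv_j(1-A_{ii}-A_{jj}+X_{ij}A_{ij})$. Summing over the columns gives
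\begin{equation*}
0\leq\la Z,HZ\ra-2\sum_iA_{ii}(HZZ^\T)_{ii}+\la H,(ZZ^\T)\circ X\circ A\ra,
\end{equation*}
where $\circ$ is the entrywise product. This product is positive semidefinite and $H\preceq D_\lambda+\|W\|I$, which proves \eqref{eq:second-order}. For \eqref{eq:rough}, take $Q=I/p$, so that $A_{ii}=1/p$, and use $D_\lambda=H+W$ and $\Gamma=-\la H,X^*\ra$.
\end{proof}

\begin{proposition}\label{prop:approximate}
Fix $\theta>0$. If $p\geq(1+\theta)r_N$, then $\Gamma=o(N\eta)$.
\end{proposition}

\begin{proof}
Suppose that $\Gamma\geq cN\eta$ along a subsequence. By \eqref{eq:rough}, we may assume that $p\eta\to\bar p\in(\frac52,\infty)$, and we have $\la L,X\ra\leq CN\eta$.

\step{Step 1: Transfer to $\cJ$.}
Let $Y'$ have unit rows and $\la L,Y'Y'^\T\ra=O(N\eta)$, and put $Z:=Y'-Y$. Since $HY=0$, we have $-\la Z,HZ\ra=\la L,X-Y'Y'^\T\ra$ and $HZ=HY'$. Equations \eqref{eq:L-bounds} and \eqref{eq:lambda-l2} give $|\lambda-2\cdot\1|+\|HY'\|_\F=O(\sqrt{N\eta})$. If $\|Q\|=O(\eta)$, then $A_{ii}=O(\eta)$, and \eqref{eq:second-order} becomes
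\begin{equation}\label{eq:prox}
\la L,X-Y'Y'^\T\ra\leq4\sum_iA_{ii}|z_i|^2+o(N\eta).
\end{equation}

Let $F_0$ be the positive multiple of $\Pi_{\cT_M}Y$ with $\|F_0\|_\F^2=N$, and put $S:=S^{F_0}$. By \eqref{eq:frobenius} and Proposition~\ref{prop:uniform}(1), the matrix $F_0$ is $C$-admissible, $\|F_0-Y\|_\F=o(\sqrt N)$, and $N\cJ(S)\leq\la L,X\ra+o(N\eta)$. Given an $O(1)$-admissible $F$, take $Y'$ from Proposition~\ref{prop:uniform}(2). We obtain, whenever $\|Q\|=O(\eta)$,
\begin{equation}\label{eq:prox-J}
\cJ(S)-\cJ(S^F)\leq\frac4N\sum_iA_{ii}|(F-F_0)_i|^2+o(\eta).
\end{equation}

Write $S=\sum_{j\leq p}s_jv_jv_j^\T$ with orthonormal $v_j$, and put $\zeta':=\la L+S,S\ra$. Along a further subsequence,
\begin{equation*}
\zeta'/\eta\longrightarrow x\qquad\text{and}\qquad\eta\sum_{j\leq p}\delta_{s_j/\eta}\longrightarrow\mu\quad\text{weakly}.
\end{equation*}
The second moments are bounded, so $\mu$ has mass $\bar p$ and $\int t\,\mu(\d t)=1$. Since $\|S-X/N\|_*=o(1)$, the eigenvalues of $Y^\T Y/N$ have the same limit $\mu$.

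Let $\sigma:=\min\operatorname{supp}\mu$. For each $\alpha>0$, take for $Q$ the normalized spectral projection of $Y^\T Y/N$ on $[0,(\sigma+\alpha)\eta]$. Then
\begin{equation}\label{eq:Q-choice}
\|Q\|=O(\eta)\qquad\text{and}\qquad\Tr A\leq(\sigma+\alpha)N\eta.
\end{equation}
With $Y'Y'^\T=X^*$, \eqref{eq:prox} gives $\Gamma\leq16(\sigma+\alpha)N\eta+o(N\eta)$. Hence $\sigma>0$.

\step{Step 2: The first-order condition.}
Put $\mathsf H:=L+S-\zeta'I$. For fixed $C_1$, let $\Pi'$ and $\Pi''$ be the spectral projections of $L$ and $S$ on $(-\infty,C_1\eta]$. The matrix $\Theta:=\eta^{-1}\Pi'\mathsf H\Pi''$ has bounded norm. For small fixed $t>0$, let $F$ be $(I-t\Theta)F_0$, rescaled so that $\|F\|_\F^2=N$. It is $O(1)$-admissible. Since $\|L\Pi'\|+\|S\|_\F^2=O(\eta)$, expansion in $t$ gives
\begin{equation*}
\cJ(S)-\cJ(S^F)=2t\Tr(\mathsf H\Theta S)+O(t^2\eta)=\frac{2t}\eta\|\Pi'\mathsf H\Pi''S^{1/2}\|_\F^2+O(t^2\eta).
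\end{equation*}
With $Q=I/p$, the right-hand side of \eqref{eq:prox-J} is $O(t^2\eta)+o(\eta)$. Letting $N\to\infty$ and then $t\downarrow0$ yields $\|\Pi'\mathsf H\Pi''S^{1/2}\|_\F^2=o(\eta^2)$.

Define probability weights $w_{aj}:=s_j(u_a\cdot v_j)^2$. The last squared norm is the sum of $w_{aj}(e_a+s_j-\zeta')^2$ over $e_a,s_j\leq C_1\eta$. The means of $|e_a|/\eta$ and $s_j/\eta$ under $w$ are bounded. Since $C_1$ is arbitrary,
\begin{equation}\label{eq:commute}
\sum_{a,j}w_{aj}\1_{\{|e_a+s_j-\zeta'|>\alpha\eta\}}=o(1)\qquad\text{for every }\alpha>0.
\end{equation}

Put $t_a:=(\zeta'-e_a)/\eta$, and let $\nu_x$ be the image of $\nu$ under $u\mapsto x-u$. By \eqref{eq:edge-measure}, it is the vague limit of $\eta\sum_a\delta_{t_a}$. For a compact interval $J\subset(0,\infty)$ with closed $\alpha$-neighborhood $J^\alpha$, \eqref{eq:commute} and $\sum_j(u_a\cdot v_j)^2\leq1$ give
\begin{equation*}
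\eta\,\#\{j:s_j/\eta\in J\}\leq\eta\,\#\{a:t_a\in J^\alpha\}+o(1).
\end{equation*}
Therefore $\mu\leq\nu_x$.

\step{Step 3: The second-order condition.}
We claim that $\mu=\nu_x$ on $(4\sigma,\infty)$. Otherwise, there are a compact interval $J$ and $\alpha>0$ with $\min J>4(\sigma+\alpha)$ and $\mu(J^\alpha)<\nu_x(J)$. Let $V$ consist of the vectors in $\operatorname{span}\{u_a:t_a\in J\}$ that are orthogonal to every $v_j$ with $s_j/\eta\in J^\alpha$. Then $\dim V\geq c/\eta$. For $S':=\Pi_V/\dim V$, \eqref{eq:commute} gives $\la S,S'\ra=o(\eta)$, and hence $\la\mathsf H,S'\ra\leq-\eta\min J+o(\eta)$.

Put $F':=\sqrt N(S')^{1/2}$, and let $F$ be the concatenation $(\sqrt{1-t}\,F_0,\sqrt t\,F')$. Then $S^F=(1-t)S+tS'$, so
\begin{equation*}
\cJ(S)-\cJ(S^F)=-t\la\mathsf H,S'\ra-O(t^2\eta)\geq t\eta\min J-O(t^2\eta)-o(\eta).
\end{equation*}
By Proposition~\ref{prop:uniform}(2), both $F_0$ and $F'$ are within $o(\sqrt N)$ of matrices with unit rows. With $Q$ as in \eqref{eq:Q-choice}, the right-hand side of \eqref{eq:prox-J} is therefore at most $4(t+t^2)(\sigma+\alpha)\eta+o(\eta)$. For small $t$, this contradicts the choice of $J$.

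\step{Step 4: The trace constraint.}
Let $\mu'$ be the image of $\mu$ under $t\mapsto x-t$. Put $b:=x-\sigma$ and $y:=(b-3\sigma)_+$. By Steps~2 and~3, the measure $\mu'$ is supported on $[0,b]$, is dominated by $\nu$, and equals $\nu$ on $[0,y)$. Its mass exceeds $\nu([0,1])=\frac52$, so $x>b>1$. We show that
\begin{equation}\label{eq:contradiction}
\int(x-u)\,\mu'(\d u)>\int_0^1(1-u)\,\nu(\d u).
\end{equation}
This is a contradiction, because both sides equal one.

If $y\geq1$, then \eqref{eq:contradiction} is immediate. Otherwise, it suffices to compare the integrals over $u\geq y$. Put $m:=\nu([y,1])\geq\frac52(1-y)$. Since the density of $\nu$ is increasing, the contribution on the right is at most $\frac12m(1-y)$. On $[y,b]$, the measure $\mu'$ has mass greater than $m$ and density at most $\frac{15}4\sqrt b$. The average of $b-u$ under this restriction is thus at least $(1-y)/(3\sqrt b)$. Moreover, $\sigma\geq(b-y)/3\geq b(1-y)/3$. Since $x-u=\sigma+(b-u)$, the contribution on the left is at least
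\begin{equation*}
\tfrac13m(1-y)\bigl(b+b^{-1/2}\bigr)\geq\tfrac23m(1-y).
\end{equation*}
This proves \eqref{eq:contradiction}.
\end{proof}

\subsection{Exact optimality}

\begin{proof}[Proof of Theorem~\ref{thm:landscape}]
Part (2) follows from Corollary~\ref{cor:shape}. For part (1), suppose that $p\geq(1+\theta)r_N$ and $\Gamma>0$ along a sequence of second-order critical points. Put $k:=\lceil\theta r/7\rceil$, so that $p\geq r+6k$ for large $N$. By Proposition~\ref{prop:approximate} and \eqref{eq:rough}, the hypotheses on $Y$ in Proposition~\ref{prop:kernel} hold.

\step{Step 1: Two consequences of duality.}
Corollary~\ref{cor:shape} gives $\|X-X^*\|_*=o(N)$. By \eqref{eq:powers}, there is $Y'$ with $Y'Y'^\T=X^*$ such that $Z:=Y'-Y$ satisfies $\|Z\|_\F^2=o(N)$. Since $HZ=D_{\lambda-\lambda^*}Y'$ and $y_i'\cdot z_i=\frac12|z_i|^2$, the terms containing $\lambda_i$ cancel in \eqref{eq:second-order}. We obtain
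\begin{equation}\label{eq:exact}
\Gamma\leq\sum_i(\lambda_i^*+3)A_{ii}|z_i|^2.
\end{equation}
Let $s_1\geq\cdots\geq s_p$ be the eigenvalues of $Y^\T Y/N$. By \eqref{eq:lambda-l2}, we have $|\lambda^*-2\cdot\1|\leq CN^{3/10}$. Choosing $Q$ to project onto an eigenvector for $s_p$ gives $\Gamma\leq CN^{13/10}s_p$. In particular, $s_p>0$, and the ratios
\begin{equation*}
q_b:=\frac\Gamma{Ns_{r+bk}},\qquad b\in\{2,\ldots,6\},
\end{equation*}
are at most $CN^{3/10}$.

Next, $0\preceq H^*\preceq D_{\lambda^*}+3I$ implies $H^*(D_{\lambda^*}+3I)^{-1}H^*\preceq H^*$. Since $H^*Y=D_{\lambda^*-\lambda}Y$,
\begin{equation*}
\sum_i\frac{(\lambda_i^*-\lambda_i)^2}{\lambda_i^*+3}\leq\la H^*,X\ra=\Gamma.
\end{equation*}
By Lemma~\ref{lem:cavity}, each $i\in B_0$ contributes at least a positive constant. Hence $|B_0|\leq C\Gamma$.

\step{Step 2: A lower bound on $q_2$.}
Let $V$ be a $k$-dimensional subspace of the span of the first $r+bk$ left singular vectors of $Y$. Then $V\subset\ker H$ and $Ns_{r+bk}\Pi_V\preceq X$. Thus $\rho_i^2\leq1/(ks_{r+bk})$, and
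\begin{equation}\label{eq:m0}
m_0\leq\frac{|B_0|}{ks_{r+bk}}\leq CN\eta\,q_b.
\end{equation}
For $b=2$, we can choose $V$ orthogonal to $u_1,\ldots,u_{r+k}$. Proposition~\ref{prop:kernel} then gives $q_2\geq c$.

\step{Step 3: An upper bound on $q_2$.}
Fix $b\in\{3,\ldots,6\}$. Let $V$ be spanned by the left singular vectors of $Y$ with indices in $(r+(b-1)k,r+bk]$, and let $Q$ be the normalized projection onto the corresponding right singular vectors. Then $A_{ii}\leq s_{r+(b-1)k}\rho_i^2$. Using $\rho_i^2\leq2+2(\rho_i-1)^2$ and $|z_i|\leq2$ in \eqref{eq:exact}, we get
\begin{equation*}
Nq_{b-1}\leq10\|Z\|_\F^2+8\sqrt N\,|\lambda^*-2\cdot\1|+CN^{3/10}|\rho-\1|^2.
\end{equation*}
Equations \eqref{eq:kernel-flat} and \eqref{eq:m0} bound $|\rho-\1|^2$ by $CN\eta(1+q_b)$. Therefore
\begin{equation*}
q_{b-1}\leq o(1)+CN^{-1/10}q_b.
\end{equation*}
Starting from $q_6\leq CN^{3/10}$, four iterations give $q_2=o(1)$, contrary to Step~2. Hence $\Gamma=0$, and uniqueness of the optimizer gives $X=X^*$.
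\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:estimates}}\label{app}

Write $\tau:=\Tr\Lambda^{-1}$, and recall from \eqref{eq:sums} that $\tau\leq CN^{11/12}$.

\subsection{The triangular factor}

By the Bartlett decomposition, the entries of $\sqrt N\,T$ above the diagonal are independent standard Gaussian variables, and $NT_{aa}^2$ has the $\chi^2$ law with $N-a+1$ degrees of freedom. Hence $\|T-I\|\leq C\sqrt{K/N}\leq CN^{-1/8}$ with high probability.

The diagonal entries $\Lambda_a$ of $\Lambda$ are nondecreasing and $T$ is upper triangular. Thus $\Lambda^{1/2}(T-I)\Lambda^{-1/2}$ is the entrywise product of $T-I$ with the matrix $(\min\{\Lambda_a,\Lambda_b\}/\sqrt{\Lambda_a\Lambda_b})_{a,b}$. The latter is positive semidefinite with unit diagonal, so this product has norm at most $\|T-I\|$. Neumann series give the bounds for $T^{-1}$ and prove \eqref{eq:T}.

\subsection{Sums of independent matrices}

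The variables $d_i$ are independent and centered, with subexponential norm at most $C\|S\|_\F$. A union bound and Chebyshev's inequality give \eqref{eq:D}. Wick's formula gives
\begin{equation*}
\E[d_ig_ig_i^\T]=S\qquad\text{and}\qquad\E[d_i^2g_ig_i^\T]=\tfrac12\|S\|_\F^2I+2S^2.
\end{equation*}
For independent symmetric $K\times K$ matrices $Z_i$, the matrix Rosenthal inequality \cite{tropp} states that
\begin{equation}\label{eq:rosenthal}
\E\Bigl\|\sum_i(Z_i-\E Z_i)\Bigr\|\leq C\sqrt{\log K}\,\Bigl\|\sum_i\E Z_i^2\Bigr\|^{1/2}+C\log K\,\bigl(\E\max_i\|Z_i\|^2\bigr)^{1/2}.
\end{equation}

First take $Z_i:=N^{-1}d_ih_ih_i^\T$, where $h_i:=\Lambda^{-1/2}g_i$. For a unit vector $v$, H\"older's inequality and the equivalence of moments of Gaussian polynomials give
\begin{equation*}
\E\bigl[d_i^2|h_i|^2(h_i\cdot v)^2\bigr]\leq C\eta\cdot\tau\cdot\eta^{-1}=C\tau.
\end{equation*}
Also, $\max_i\|Z_i\|$ has $L^2$ norm at most $C\sqrt\eta\,(\tau/N)\log^2N$. The right-hand side of \eqref{eq:rosenthal} is thus $O(N^{-1/24}\log N)=o(\eps)$, and Markov's inequality proves \eqref{eq:first}.

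Next take $Z_i:=N^{-1}d_i^2g_ig_i^\T$. In the same way, $\|\sum_i\E Z_i^2\|\leq C\eta^2K/N$, and $\max_i\|Z_i\|$ has $L^2$ norm at most $C\eta(K/N)\log^3N$. This proves \eqref{eq:second}.

\subsection{The bulk resolvent}

Condition on $G$. For a fixed unit vector $w\in\cT^\perp$, the variable $|R^{1/2}w|$ has the law of $(\sum_{a>K}\omega_a^2/e_a)^{1/2}$, where $\omega$ is uniform on the unit sphere of $\R^{N-K}$. Its mean is at most $\sqrt{\bar m}$, and it is $CN^{1/12}$-Lipschitz in $\omega$. Since $R$ vanishes on $\cT$, concentration on the sphere gives, for every fixed unit vector $w\in\R^N$,
\begin{equation*}
\P\bigl(|R^{1/2}w|>1+\eps/4\mid G\bigr)\leq C\exp(-c\eps^2N^{5/6}).
\end{equation*}
The spaces $D\cT+\R^B$ are determined by $G$ and have dimension at most $2K$. Their unit spheres, over all $B$ with $|B|\leq K$, have $N^{-1}$-nets of total size $\exp(CK\log N)$. Since $K\log N=o(\eps^2N^{5/6})$, a union bound proves \eqref{eq:bulk}.

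\subsection{Small sets of rows}

Fix $k\geq\log^2N$ and a nonempty set $B$, and let $G_B$ consist of the rows of $G$ indexed by $B$. Define
\begin{equation*}
\varphi(G_B):=\sup_{A\in\R^{K\times k},\ \|A\|\leq2}\bigl\{\|G_BA\|_\F-4\sqrt\tau\,\|\Lambda^{1/2}A\|_\F\bigr\}.
\end{equation*}
This function is $2$-Lipschitz. For $\Sigma:=(|B|I+\tau\Lambda)^{-1}$, the Gaussian Chevet inequality \cite[Section 8.7]{vershynin} gives
\begin{equation*}
\E\|G_B\Sigma^{1/2}\|\leq\sqrt{\Tr\Sigma}+\sqrt{|B|\,\|\Sigma\|}\leq2.
\end{equation*}
Thus $\|G_B\Sigma^{1/2}\|\leq4$ with probability at least $\frac12$, and on this event $\varphi(G_B)\leq8\sqrt{|B|k}$. Gaussian concentration gives $\P(\varphi(G_B)>9\sqrt{|B|k})\leq e^{-|B|k/8}$. The sum of these probabilities over all $B$ and $k$ tends to zero.

Let the columns of $Z\in\R^{N\times k}$ be an orthonormal basis of $V$, and take $A:=T^{-1}U^\T Z$. By \eqref{eq:T}, we have $\|A\|\leq2$ and $\|\Lambda^{1/2}A\|_\F^2\leq4(k/N)\la L_\eta,X_V\ra$. Therefore
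\begin{equation*}
\la\Pi_\cT I_B\Pi_\cT,X_V\ra=\frac1k\|G_BA\|_\F^2\leq C|B|+\frac{C\tau}N\la L_\eta,X_V\ra.
\end{equation*}
Since $\tau/N=o(\eps)$, this proves \eqref{eq:sparse}.\qed

\end{document}
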